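\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oI}{\overline{\mathcal I}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
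\newcommand{\vp}{\varphi}

\title[Condensing zero-range processes]{Hydrodynamic limit and large deviations for condensing zero-range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Zero-range process, condensation, hydrodynamic limit, large deviations, gradient flows, Dirichlet conditions}

\begin{abstract}
We prove the hydrodynamic limit for symmetric condensing zero-range processes with supercritical initial data, in every dimension. The limit solves a saturated diffusion equation in the space of measures, in which the condensate is a reservoir that imposes a Dirichlet condition on the surrounding fluid. In dimension one we also prove the full dynamical large deviation principle. Its rate function is an energy-dissipation functional in which, following an idea of Erbar and Meglioli, the Dirichlet condition is part of the finiteness of the dissipation. In higher dimensions the corresponding large deviation principle is shown to be false.
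\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zero-range process on the discrete torus $\T_N^d=(\mathbb Z/N\mathbb Z)^d$, $N\ge3$, with generator
\begin{equation}\label{eq:gen}
L_Nf(\eta)=N^2\sum_{x}\sum_{y\sim x}g(\eta_x)\big[f(\eta-e_x+e_y)-f(\eta)\big]\;.
\end{equation}
Here $\eta_x\in\mathbb N_0$ is the number of particles at $x$, and $e_x$ is the configuration with a single particle, at $x$. Writing $g(k)!=g(1)\cdots g(k)$ and $g(0)!=1$, we assume throughout that
\begin{equation}\label{eq:ass}
g(0)=0\;,\qquad g(k)>0\ \text{ for }k\ge1\;,\qquad \lim_{k\to\infty}g(k)=1\;,\qquad \sum_k\frac{k}{g(k)!}<\infty\;.
\end{equation}
The standard examples \cite{Ev} are $g(k)=1+b/k$ with $b>2$, and $g(k)=1+b/k^\beta$ with $b>0$, $0<\beta<1$. The product measures with marginals
\[
\nu_z(k)=\frac{z^k}{Z(z)\,g(k)!}\;,\qquad Z(z)=\sum_k\frac{z^k}{g(k)!}\;,
\]
are reversible. They exist only for fugacities $z\in[0,1]$, so that their density $R(z)=\sum_kk\nu_z(k)$ is at most $\rho_c:=R(1)<\infty$. In the standard examples at equilibrium, the mass in excess of $\rho_c$ condenses on a single site \cite{JMP,GSS,AL}. Our goal is to describe the evolution of the empirical measure
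\[
\pi^N_t=N^{-d}\sum_x\eta_x(t)\,\delta_{x/N}\in\cM_+(\T^d)
\]
when the density is allowed to exceed $\rho_c$.

The expected limit is the saturated diffusion equation
\begin{equation}\label{eq:PDE}
\partial_t\rho=\Delta\Phi(\rho)\;,\qquad \Phi(r):=R^{-1}(r\wedge\rho_c)\;,
\end{equation}
see \cite{SH} for a heuristic discussion of hydrodynamics in the condensed regime. The entropy method of \cite{GPV}, as presented in \cite{KL}, needs equilibrium states at all densities. Coupling methods need $g$ to be non-decreasing, which \eqref{eq:ass} excludes. Stamatakis \cite{St} derived \eqref{eq:PDE} for regular subcritical profiles by the relative entropy method. For general profiles, Loulakis and Stamatakis \cite{LS} obtained a one-block estimate, one side of the two-blocks estimate, and an equation for generalised Young measures, which is not closed in terms of the density. To our knowledge these are the strongest results available, and both the supercritical hydrodynamic limit and the dynamical large deviations have remained open.

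Our starting point is the work of Erbar and Meglioli \cite{EM} on diffusion equations with constant Dirichlet data. In the geometry of Figalli and Gigli \cite{FG}, the boundary of the domain stores mass at no cost in energy. It is shown in \cite{EM} that no boundary condition has to be imposed on the continuity equation. The Dirichlet condition follows from finiteness of the slope, and once it is built into the dissipation functional a chain rule holds. A condensate is a reservoir of the same kind, except that its position is an unknown of the problem. We show that this point of view supplies the condition needed to close \eqref{eq:PDE} on measures, and that it identifies the large deviation rate function.
\medskip

We now state the results. Let $\cM_+(\T^d)$ be the space of finite non-negative measures on the unit torus, with the weak topology. For $\mu=\rho\,du+\mu^s$ with $\mu^s$ singular, the \emph{fugacity} and the \emph{condensate} of $\mu$ are
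\[
\vp_\mu:=\Phi(\rho)\;,\qquad \sigma_\mu:=\mu-R(\vp_\mu)\,du=(\rho-\rho_c)_+\,du+\mu^s\;.
\]
A \emph{weak solution} of \eqref{eq:PDE} is a curve with $\partial_t\mu_t=\Delta\vp_{\mu_t}$ such that $\vp_{\mu_t}$ has trace $1$ on $\sigma_{\mu_t}$, see Definition \ref{def:sol}. The trace condition is automatic for absolutely continuous measures. Let $\cM_0(\T^d)$ be the set of finite measures that are increasing limits of non-negative measures in $H^{-1}(\T^d)$. It contains all integrable densities, surface measures on smooth hypersurfaces and, if $d=1$, all finite measures. The notion of convergence in energy used below is convergence in a discrete $L^1+H^{-1}$ norm, see Definition \ref{def:energy}.

\begin{theorem}\label{thm:hydro}
Let $d\ge1$ and $\mu_0\in\cM_0(\T^d)$. There is a unique weak solution $(\mu_t)$ of \eqref{eq:PDE} starting from $\mu_0$. If the initial configurations converge in energy to $\mu_0$, then for every $t>0$ the configurations at time $t$ converge in energy to $\mu_t$.

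In particular, $\pi^N_0\to\mu_0$ in probability implies $\pi^N_t\to\mu_t$ in probability in each of the following cases:
\begin{enumerate}
\item[(i)] $d=1$ and $\mu_0$ is any finite non-negative measure;
\item[(ii)] $d\ge1$, $\mu_0=\rho_0\,du$ with $\rho_0\in L^1(\T^d)$, and
\begin{equation}\label{eq:UI}
\lim_{M\to\infty}\limsup_{N\to\infty}\E\Big[N^{-d}\sum_x\eta_x(0)\one_{\{\eta_x(0)>M\}}\Big]=0\;.
\end{equation}
In this case $\mu_t$ is absolutely continuous for all $t$.
\end{enumerate}
\end{theorem}

For instance, let $d=1$ and let $\mu_0$ consist of a subcritical density and finitely many atoms. Until the first atom is exhausted, the density between the atoms solves the Dirichlet problem for \eqref{eq:PDE} with boundary value $\rho_c$. Without the trace condition the limit would not be determined, since the constant curve $\mu_t=\delta_0$ also satisfies $\partial_t\mu_t=\Delta\vp_{\mu_t}$.
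\medskip

For the second result let $d=1$, and denote derivatives in space by a prime. The \emph{free energy} of $\mu=\rho\,du+\mu^s$ is
\begin{equation}\label{eq:F}
\cF(\mu):=\int_\T F(\rho)\,du\;,\qquad F(r):=\sup_{0<z\le1}\Big[r\log z+\log\frac{Z(1)}{Z(z)}\Big]\;.
\end{equation}
The function $F$ vanishes on $[\rho_c,\infty)$, so the condensate carries no energy. Let $\cA$ be the set of all $\mu$ such that $\vp_\mu\in H^1(\T)$ and its continuous representative equals $1$ on the support of $\sigma_\mu$. In analogy with \cite{EM}, the \emph{dissipation} is
\[
\oI(\mu):=\int_\T\frac{|\vp_\mu'|^2}{\vp_\mu}\,du\quad\text{if }\mu\in\cA\;,\qquad \oI(\mu):=+\infty\quad\text{otherwise}\;,
\]
with the convention $0/0=0$. For a continuous curve $(\mu_t)_{t\in[0,T]}$ we write $\vp_t=\vp_{\mu_t}$ and set
\begin{equation}\label{eq:L}
\cL_T(\mu):=\cF(\mu_T)-\cF(\mu_0)+\frac12\inf_j\int_0^T\Big[\int_\T\frac{j_t^2}{\vp_t}\,du+\oI(\mu_t)\Big]dt\;.
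\end{equation}
The infimum runs over all $j\in L^2([0,T]\times\T)$ with $\partial_t\mu+j'=0$ in distributions. For discontinuous curves we put $\cL_T=+\infty$. Finally, fix $\alpha\in(0,1)$, let $\PP_N$ be the law on $[0,T]$ of the stationary process with marginals $\nu_\alpha$, and set
\[
\cH(\mu):=\cF(\mu)+\mu(\T)\log\frac1\alpha+\log\frac{Z(\alpha)}{Z(1)}\;.
\]

\begin{theorem}\label{thm:LDP}
Let $d=1$. Under $\PP_N$, the curves $\pi^N$ satisfy a large deviation principle in the Skorokhod space $D([0,T];\cM_+(\T))$ with speed $N$ and good rate function
\[
\cS(\mu):=\cH(\mu_0)+\tfrac12\cL_T(\mu)\;.
\]
Moreover, if $\mu$ is continuous and $\int_0^T\oI(\mu_t)\,dt<\infty$, then
\begin{equation}\label{eq:MFT}
\tfrac12\cL_T(\mu)=\inf\Big\{\int_0^T\!\!\int_\T\vp h^2\,du\,dt\;:\;\partial_t\mu=\vp''-2(\vp h)'\Big\}\;.
\end{equation}
\end{theorem}

The right-hand side of \eqref{eq:MFT} is the action of macroscopic fluctuation theory \cite{MFT}. Neither the assumption on the initial data in Theorem \ref{thm:hydro} nor the restriction to $d=1$ in Theorem \ref{thm:LDP} can be dropped. The reason is that in higher dimensions a point cannot carry a Dirichlet condition.

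\begin{proposition}\label{prop:frozen}
Let $d\ge2$, $T>0$ and $\mu_0\in\cM_+(\T^d)$. There are deterministic initial configurations for which $\pi^N_t\to\mu_0$ in probability, uniformly in $t\in[0,T]$. Consequently, for large $T$, there is no large deviation principle under $\PP_N$ with speed $N^d$ whose rate function is at least the $d$-dimensional version of the action \eqref{eq:MFT} on smooth subcritical curves.
\end{proposition}

Let us comment on the proofs. Both rest on Proposition \ref{prop:static}, which describes the limits of laws with bounded Dirichlet form. It replaces the one-block and two-blocks estimates and needs no cut-off of large densities. In dimension one it shows that a bounded Dirichlet form forces the fugacity to equal $1$ on the condensate. This is the microscopic counterpart of the slope estimate in \cite{EM}.

For Theorem \ref{thm:hydro} we differentiate the $H^{-1}$ distance between the process and a mollified solution. The use of this norm in hydrodynamics is classical, see \cite{CY,FS} and \cite[Chap.~5]{KL}. Condensation produces two additional terms. The one due to the condensate of the process has a favourable sign, and the one due to the condensate of the solution vanishes by the trace condition.

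For Theorem \ref{thm:LDP} the main task is to approximate a curve of finite cost by curves with bounded drift $h$. The regularisation in \cite{EM} uses convolution, a cut-off near a fixed boundary and a concavity assumption that we do not have. We use instead the resolvent of \eqref{eq:PDE}, which is an obstacle problem and so produces the trace condition by itself. The same approximation gives a chain rule for $\cF$.
\medskip

We close with some further related work. Dynamical large deviations go back to \cite{KOV}. For zero-range processes without condensation they were studied in \cite{BKL}, and matching upper and lower bounds were obtained in \cite{FeG,FGH}. Their relation to gradient flows is discussed in \cite{ADPZ,DSZ}, and a finite energy condition is part of the rate function for boundary driven exclusion in \cite{BLM}. We phrase the large deviation bounds in terms of relative entropies, as in \cite{Ma}. Measure solutions of diffusion equations with bounded non-linearity, and the role of capacity for their singular part, are studied in \cite{PST}. We do not treat asymmetric jumps or rates without a limit, and we do not identify the rate function for $d\ge2$.

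\subsection*{Organization of the paper}
Section 2 introduces weak solutions and convergence in energy. In Section 3 we characterise limits of laws with bounded Dirichlet form. Section 4 contains the proofs of Theorem \ref{thm:hydro} and Proposition \ref{prop:frozen}, and Section 5 that of Theorem \ref{thm:LDP}. The resolvent and the well-posedness of \eqref{eq:PDE} are treated in two appendices.

\section{The condensate as a reservoir}

We write $g^*=\sup_kg(k)\in[1,\infty)$ and denote by $P_\delta=e^{\delta\Delta}$ the heat semigroup on $\T^d$.

\subsection{Properties of the equilibria}
By \eqref{eq:ass}, the series $Z$ has radius of convergence $1$, and $R$ is continuous on $[0,1]$. A shift of the summation index gives
\begin{equation}\label{eq:moment}
\sum_kg(k)(k-1)\,\nu_z(k)=zR(z)\;.
\end{equation}

\begin{lemma}\label{lem:R}
There is $c_0>0$ such that $c_0\le R'(z)\le Z(1)^2R'(\bar z)$ for $0\le z\le\bar z<1$.
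\end{lemma}

\begin{proof}
The variance of $\nu_z$ is $zR'(z)$. By the Cauchy--Schwarz inequality it lies between $\nu_z(0)$ times the second moment and the second moment. Since $1\le Z(z)\le Z(1)$, we get $Z(1)^{-2}A(z)\le R'(z)\le A(z)$, where $A(z)=\sum_{k\ge1}k^2z^{k-1}/g(k)!$ is increasing and $A(0)>0$.
\end{proof}

In particular $\Phi$ is well defined, non-decreasing and Lipschitz.

\subsection{Weak solutions}

\begin{definition}\label{def:sol}
A measure $\mu\in\cM_+(\T^d)$ satisfies the \emph{reservoir condition} if
\begin{equation}\label{eq:res}
\lim_{\delta\to0}\int(1-P_\delta\vp_\mu)\,d\sigma_\mu=0\;.
\end{equation}
A \emph{weak solution} of \eqref{eq:PDE} is a continuous curve in $\cM_+(\T^d)$ such that $\partial_t\mu_t=\Delta\vp_{\mu_t}$ in distributions and $\mu_t$ satisfies \eqref{eq:res} for a.e.~$t$.
\end{definition}

\begin{remark}\label{rem:ident}
Absolutely continuous measures and elements of $\cA$ satisfy \eqref{eq:res}. Suppose that $\mu=R(\vp)\,du+\sigma$ with $0\le\vp\le1$, $\sigma\ge0$ and $\int(1-P_\delta\vp)\,d\sigma\to0$. Then the absolutely continuous part of $\sigma$ vanishes on $\{\vp<1\}$. Hence $\vp=\vp_\mu$, $\sigma=\sigma_\mu$, and \eqref{eq:res} holds.
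\end{remark}

The reservoir condition will be used through the non-negative function
\[
\omega_\delta[\mu]:=\big|R(P_\delta\vp_\mu)-P_\delta R(\vp_\mu)\big|+(1-P_\delta\vp_\mu)\,P_\delta\sigma_\mu\;.
\]

\begin{lemma}\label{lem:defect}
For every $\mu\in\cM_+(\T^d)$ and $z\in[0,1]$ we have, pointwise on $\T^d$,
\begin{equation}\label{eq:defect}
(z-P_\delta\vp_\mu)\big(R(z)-P_\delta\mu\big)\ge(z-P_\delta\vp_\mu)\big(R(P_\delta\vp_\mu)-P_\delta\mu\big)\ge-\omega_\delta[\mu]\;.
\end{equation}
If $(\mu_t)$ is a weak solution, then $\int_0^T\!\int\omega_\delta[\mu_t]\,du\,dt\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
The first inequality is the monotonicity of $R$. The second follows from $P_\delta\mu=P_\delta R(\vp_\mu)+P_\delta\sigma_\mu$ and $z\le1$. The first term of $\omega_\delta[\mu]$ is bounded by $\rho_c$ and tends to zero a.e. The integral of the second equals $\int(1-P_{2\delta}\vp_\mu)\,d\sigma_\mu\le\mu(\T^d)$. We conclude by \eqref{eq:res} and dominated convergence.
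\end{proof}

\subsection{Convergence in energy}
Functions on $\T^d_N$ are identified with step functions on $\T^d$. Continuous functions on $\T^d$ are evaluated at the points $x/N$ when they appear in lattice expressions. We put
\[
\langle f,h\rangle=N^{-d}\sum_xf_xh_x\;,\qquad \Delta_Nf_x=N^2\sum_{y\sim x}(f_y-f_x)\;,\qquad\|\zeta\|_{-1}^2=\langle\zeta,(-\Delta_N)^{-1}\zeta\rangle\;,
\]
the last for $\zeta$ of mean zero. Define
\begin{align*}
\|f\|_N&:=\min\big\{\|b\|_{L^1}+\|\zeta\|_{-1}\;:\;f=b+\zeta,\ \langle\zeta,1\rangle=0\big\}\\
&\phantom{:}=\max\big\{\langle f,h\rangle\;:\;\|h\|_\infty\le1,\ \langle h,-\Delta_Nh\rangle\le1\big\}\;.
\end{align*}
The two expressions agree by duality in finite dimensions.

\begin{definition}\label{def:energy}
Random configurations $\eta^N$ \emph{converge in energy} to $\mu\in\cM_+(\T^d)$ if
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\E\big[1\wedge\|\eta^N-P_\delta\mu\|_N\big]=0\;.
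\]
\end{definition}

\begin{lemma}\label{lem:energy}
Convergence in energy implies that the empirical measures converge to $\mu$ in probability. The converse holds if $d=1$, and in any dimension under \eqref{eq:UI}.
\end{lemma}

\begin{proof}
The first claim follows by testing with smooth functions. For the converse, let $h$ be admissible in the maximum above. Uniformly in $h$,
\[
\langle\eta^N-P_\delta\mu,h\rangle=\int\eta^N(h-P_\delta h)\,du+\int h\,P_\delta(\eta^N-\mu)\,du+o(1)\;.
\]
For fixed $\delta$, the function $P_\delta(\eta^N-\mu)$ tends to zero uniformly, in probability. The bound on the discrete gradient of $h$ gives $\|h-P_\delta h\|_{L^2}\le C(\delta^{1/2}+N^{-1})$. So the first integral is at most $CM(\delta^{1/2}+N^{-1})+2\langle\eta^N,\one_{\{\eta^N>M\}}\rangle$ for any $M$, which suffices under \eqref{eq:UI}. If $d=1$, we use instead $\|h-P_\delta h\|_\infty\le C(\delta^{1/4}+N^{-1/2})$.
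\end{proof}

\begin{remark}
Convergence in energy allows for large initial clusters. Let the $\eta^N_x$ be independent, with means $\rho_0(x/N)$ for a continuous $\rho_0$ and variances at most $v_N$. They converge in energy to $\rho_0\,du$ as soon as $v_NN^{-d}\operatorname{tr}(-\Delta_N)^{-1}\to0$. This means $v_N=o(N^2/\log N)$ for $d=2$ and $v_N=o(N^2)$ for $d\ge3$.
\end{remark}

\section{Characterisation of limits with bounded Dirichlet form}

The \emph{mass} of a configuration is $\langle\eta,1\rangle$. Let $\Pi$ be a probability measure on the finite set of configurations of mass at most $m$. We define
\[
\psi_x(\xi):=\sqrt{g(\xi_x+1)\,\Pi(\xi+e_x)}\;,\qquad D_N(\Pi):=N^{2-d}\sum_{\{x,y\}:\,x\sim y}\ \sum_\xi\big(\psi_x(\xi)-\psi_y(\xi)\big)^2\;.
\]
For every function $G$ of the configuration we have
\begin{equation}\label{eq:palm}
\E_\Pi\big[g(\eta_x)\,G(\eta-e_x)\big]=\sum_\xi\psi_x(\xi)^2\,G(\xi)\;,
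\end{equation}
and in particular $\sum_\xi\psi_x(\xi)^2\le g^*$. Let $\nu$ be the product of the measures $\nu_\alpha$ and $f=d\Pi/d\nu$. From $g(\xi_x+1)\nu(\xi+e_x)=\alpha\nu(\xi)$ we see that $N^dD_N(\Pi)=-\int\sqrt f\,L_N\sqrt f\,d\nu$ is the usual Dirichlet form. We recall the Donsker--Varadhan bound for it. Relative entropy is denoted by $\Ent$.

\begin{lemma}\label{lem:DV}
Let $\QQ$ be a law on paths of mass at most $m$, and let $\Pi$ be the average of its one-time marginals over $[0,T]$. Then $T\,D_N(\Pi)\le N^{-d}\Ent(\QQ|\PP_N)$.
\end{lemma}

\begin{proof}
Let $v=\sqrt{f+\eps}$ and $V=\int_0^T(L_Nv/v)(\eta(t))\,dt$. Under $\PP_N$, the variable $e^{-V}v(\eta(T))/v(\eta(0))$ has mean one. By reversibility, so does $e^{-V}v(\eta(0))/v(\eta(T))$. The Cauchy--Schwarz inequality gives $\E_{\PP_N}e^{-V}\le1$. Hence
\[
\Ent(\QQ|\PP_N)\ge-\E_\QQ V=-T\int\frac fv\,L_Nv\,d\nu\;,
\]
and we let $\eps\to0$.
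\end{proof}

Every configuration $\eta$ of mass at most $m$ satisfies
\begin{equation}\label{eq:pointmass}
-N^{-d}\log\nu(\eta)\le\log Z(\alpha)+m\log(g^*/\alpha)\;.
\end{equation}
So the lemma gives a bound independent of $N$ for the process started from any such configuration.

To a configuration we associate the triple $Y^N=(\pi^N,\gamma^N,(p_k^N)_{k\ge0})$, where $\pi^N$ is its empirical measure and $\gamma^N$, $p^N_k$ are the step functions $g(\eta_x)$ and $\one_{\{\eta_x=k\}}$. It belongs to the set $\cY$ of all $Y=(\mu,\vp,(p_k))$ with
\[
\mu(\T^d)\le m\;,\qquad0\le\vp\le g^*\;,\qquad p_k\ge0\;,\qquad\sum_kp_k\le1\;,\qquad\sum_kk\int p_k\,du\le m\;.
\]
With the weak topology for $\mu$ and the weak-$*$ topology of $L^\infty$ for the other components, $\cY$ is compact and metrisable. Since $g(k)(k-1)-k=o(k)$, the function
\[
q(Y):=\mu(\T^d)+\sum_k\big(g(k)(k-1)-k\big)\int p_k\,du
\]
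is continuous on $\cY$. Note that $q(Y^N)=\langle g(\eta),\eta-1\rangle$.

\begin{proposition}\label{prop:static}
Let $\Pi_N$ be laws on configurations of mass at most $m$ with $D_N(\Pi_N)\le K$. Let $Y=(\mu,\vp,(p_k))$ be a limit in law of $Y^N$ along a subsequence.
\begin{enumerate}
\item[(i)] Almost surely $\vp\le1$, the measure $\sigma:=\mu-R(\vp)\,du$ is non-negative, and
\begin{equation}\label{eq:q}
q(Y)=\int\vp R(\vp)\,du+\sigma(\T^d)\;.
\end{equation}
\item[(ii)] If $d=1$, then almost surely $\mu\in\cA$ and $\vp=\vp_\mu$. Moreover $\E\,\oI(\mu)\le4K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Removing one particle changes each component of $Y^N$ by $O(N^{-d})$ in total variation. So for $\chi\in C(\cY)$ it changes $\chi(Y^N)$ by $o(1)$, uniformly in the configuration. We use this in Steps 1 and 2.
\smallskip

\emph{Step 1: Local equilibrium.}
For $y\in\T_N^d$ let $|y|$ be the graph distance to $0$. The Cauchy--Schwarz inequality and the triangle inequality along a path from $0$ to $y$ give
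\[
N^{-d}\sum_{x,\xi}\big|\psi_x^2-\psi_{x+y}^2\big|\le2\sqrt{g^*}\Big(N^{-d}\sum_{x,\xi}(\psi_x-\psi_{x+y})^2\Big)^{1/2}\le2\sqrt{g^*K}\,\frac{|y|}N\;.
\]
Fix $k\ge0$, and $f\in C(\T^d)$, $\chi\in C(\cY)$ bounded by $1$. For $y\ne0$ we apply \eqref{eq:palm} at the sites $x$ and $x+y$ to $G(\xi)=\one_{\{\xi_x=k\}}\chi(Y^N(\xi))$. Uniformly in $y$, this yields
\[
\Big|\E\Big[\chi(Y^N)N^{-d}\sum_xf(\tfrac xN)\Big(g(k+1)\one_{\{\eta_x=k+1\}}-g(\eta_{x+y})\one_{\{\eta_x=k\}}\Big)\Big]\Big|\le2\sqrt{g^*K}\,\frac{|y|}N+o(1)\;.
\]
We average over $y/N$ against the kernel of $P_\delta$, the term $y=0$ having vanishing weight. The map $\vp\mapsto P_\delta\vp$ is continuous on $\cY$ with values in $C(\T^d)$. So we can let $N\to\infty$ and obtain
\[
\Big|\E\Big[\chi(Y)\int f\,\big(g(k+1)p_{k+1}-p_kP_\delta\vp\big)\,du\Big]\Big|\le C\sqrt\delta\;.
\]
Letting $\delta\to0$ and varying $\chi$ and $f$, we find that almost surely $g(k+1)p_{k+1}=\vp p_k$ for all $k$. Moreover $\sum_kp_k=1$, because $\int(1-\sum_{k\le M}p^N_k)\,du\le m/M$. Hence $Z(\vp)<\infty$ a.e., which means $\vp\le1$, and $p_k=\nu_\vp(k)$. The inequality $\mu\ge\sum_{k\le M}kp_k\,du$ holds in the limit for every $M$, so that $\sigma\ge0$. Finally, \eqref{eq:q} follows from \eqref{eq:moment}.
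\smallskip

\emph{Step 2: The dissipation bound.}
From now on $d=1$. Put $\mathsf e(\xi)=\sum_x(\psi_{x+1}(\xi)-\psi_x(\xi))^2$, so that $N\sum_\xi\mathsf e(\xi)\le K$. For $B\in C^\infty(\T)$, summation by parts and Young's inequality give, for every $\xi$,
\[
\sum_x\psi_x^2\big(B(\tfrac xN)-B(\tfrac{x-1}N)\big)\le N\mathsf e(\xi)+\frac1{2N}\sum_x(\psi_x^2+\psi_{x+1}^2)B(\tfrac xN)^2\;.
\]
Take $B_1,\dots,B_n\in C^\infty(\T)$ and a continuous partition of unity $\chi_1,\dots,\chi_n$ on $\cY$. We multiply the inequality for $B_i$ by $\chi_i(Y^N(\xi))$, sum over $i$ and $\xi$, and use \eqref{eq:palm}. In the limit,
\[
\E\sum_i\chi_i(Y)\int\vp\,(B_i'-B_i^2)\,du\le K\;.
\]
Optimising over the partition replaces the sum by a maximum over $i$. Letting the $B_i$ run through a dense sequence, monotone convergence gives $\E\sup_B\int\vp(B'-B^2)\,du\le K$. By the Riesz theorem in $L^2(\vp\,du)$, almost surely $\vp\in H^1(\T)$, and $\E\int|\vp'|^2/\vp\,du\le4K$.
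\smallskip

\emph{Step 3: The trace on the condensate.}
For $y\ne0$ we apply \eqref{eq:palm} at $x$ and $x+y$ to $G(\xi)=\xi_x$. As $\sum_x\xi_x\le mN$, we get
\[
\Big|\E\,\frac1N\sum_x\big(g(\eta_x)(\eta_x-1)-g(\eta_{x+y})\eta_x\big)\Big|\le m\sum_\xi\max_x\big|\psi_x^2-\psi_{x+y}^2\big|\;.
\]
In dimension one we have
\[
\max_x|\psi_x-\psi_{x+y}|\le\sqrt{|y|\,\mathsf e}\;,\qquad\max_x\psi_x\le\Big(\frac1N\sum_x\psi_x^2\Big)^{1/2}+\sqrt{N\mathsf e}\;.
\]
So the right-hand side above is at most $2m\sqrt{K|y|/N}\,(\sqrt{g^*}+\sqrt K)$. Averaging over $y$ as in Step 1, we arrive at
\[
\Big|\E\Big[q(Y)-\int P_\delta\vp\,d\mu\Big]\Big|\le C\delta^{1/4}\;.
\]
By Step 2, $\vp$ is continuous, and we may let $\delta\to0$. In view of \eqref{eq:q}, the result is $\E\int(1-\vp)\,d\sigma=0$. Thus $\vp=1$ on the support of $\sigma$, and Remark \ref{rem:ident} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:hydro}}

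\begin{proof}
Existence, uniqueness and absolute continuity of the solution are shown in Lemma \ref{lem:exist}. The cases (i) and (ii) follow from the general statement and Lemma \ref{lem:energy}.

Fix $T,\delta>0$ and $\eps\in(0,1)$, and write
\[
\rho^\delta_t=P_\delta\mu_t\;,\qquad\vp^\delta_t=P_\delta\vp_{\mu_t}\;,\qquad\Omega(\delta)=\int_0^T\!\!\int\omega_\delta[\mu_t]\,du\,dt\;.
\]
We first consider an arbitrary sequence of deterministic initial configurations with $\|\eta(0)-\rho^\delta_0\|_N\le\eps$. For large $N$ their mass is at most $m:=\mu_0(\T^d)+1$.
\smallskip

\emph{Step 1: Evolution of the $H^{-1}$ norm.}
Write $\eta(0)-\rho_0^\delta=b+\zeta_0$ with $\|b\|_{L^1}+\|\zeta_0\|_{-1}\le\eps$. We keep $b$ fixed in time and set
\[
r_t:=\rho_0^\delta+\int_0^t\Delta_N\vp_s^\delta\,ds\;,\qquad\zeta_t:=\eta(t)-r_t-b\;.
\]
Then $\zeta_t$ has mean zero. Since $\partial_t\rho^\delta=\Delta\vp^\delta$ and $\vp_t^\delta$ is bounded in $C^4(\T^d)$, we have $r_t-\rho^\delta_t\to0$ uniformly as $N\to\infty$.

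Put $\lambda_i(k)=|1-e^{2\pi\mathrm ik_i/N}|^2$. For neighbours $x,y$ in direction $i$, Fourier expansion and the symmetry between the directions give
\[
\|e_y-e_x\|_{-1}^2=N^{-2d-2}\sum_{k\in\T_N^d\setminus\{0\}}\frac{\lambda_i(k)}{\sum_l\lambda_l(k)}\le\frac{N^{-d-2}}d\;.
\]
A jump from $x$ to $y$ changes $\frac12\|\zeta\|^2_{-1}$ by $\langle(-\Delta_N)^{-1}\zeta,e_y-e_x\rangle+\frac12\|e_y-e_x\|_{-1}^2$. Summing over all jumps, we obtain for a.e.~$t$
\[
\frac d{dt}\,\frac12\E\|\zeta_t\|_{-1}^2\le\E\big[-\langle g(\eta(t))-\vp_t^\delta,\zeta_t\rangle+\langle g(\eta(t)),1\rangle\big]\;.
\]
As $|g-\vp^\delta|\le g^*$, it follows that
\begin{equation}\label{eq:H-1}
\frac12\E\|\zeta_T\|_{-1}^2\le\frac{\eps^2}2+g^*T\eps-\int_0^T\E\,W\big(Y^N(\eta(t)),\vp^\delta_t,\rho^\delta_t\big)\,dt+o(1)\;.
\end{equation}
Here, for $Y=(\hat\mu,\hat\vp,(\hat p_k))\in\cY$ and $a,\varrho\in C(\T^d)$,
\[
W(Y,a,\varrho):=q(Y)-\int\hat\vp\,\varrho\,du-\int a\,d\hat\mu+\int a\varrho\,du\;.
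\]

\emph{Step 2: The sign of $W$.}
Let $\tau$ be uniform on $[0,T]$ and independent of the process. By Lemma \ref{lem:DV} and \eqref{eq:pointmass}, the laws of $\eta(\tau)$ satisfy the assumption of Proposition \ref{prop:static}. The variables $(\tau,Y^N(\eta(\tau)),\vp^\delta_\tau,\rho^\delta_\tau)$ take values in a compact set on which $W$ is continuous, and the law of $(\tau,\vp^\delta_\tau,\rho^\delta_\tau)$ does not depend on $N$. For any limit point, Proposition \ref{prop:static}(i) gives $\hat\vp\le1$, $\hat\sigma:=\hat\mu-R(\hat\vp)\,du\ge0$, and
\[
W(Y,\vp^\delta_\tau,\rho^\delta_\tau)=\int(\hat\vp-\vp^\delta_\tau)\big(R(\hat\vp)-\rho^\delta_\tau\big)\,du+\int(1-\vp_\tau^\delta)\,d\hat\sigma\;.
\]
The second integral is non-negative. By \eqref{eq:defect}, the first is at least $-\int\omega_\delta[\mu_\tau]\,du$. So the lower limit of the time integral in \eqref{eq:H-1} is at least $-\Omega(\delta)$, and
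\begin{equation}\label{eq:final}
\limsup_{N\to\infty}\E\|\eta(T)-\rho^\delta_T\|_N\le\eps+\big(\eps^2+2g^*T\eps+2\Omega(\delta)\big)^{1/2}\;.
\end{equation}

\emph{Step 3: Random initial data.}
Since the sequence was arbitrary, \eqref{eq:final} holds uniformly over all initial configurations with $\|\eta(0)-\rho_0^\delta\|_N\le\eps$. If the initial data converge in energy to $\mu_0$, the probability that this condition fails vanishes as $N\to\infty$ and then $\delta\to0$. By Lemma \ref{lem:defect}, also $\Omega(\delta)\to0$. Letting finally $\eps\to0$ shows that $\eta(T)$ converges in energy to $\mu_T$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:frozen}}

\begin{proof}
Suppose first that $\mu_0=\sum_im_i\delta_{u_i}$ is a finite sum of atoms, and take any deterministic configurations with $\pi_0^N\to\mu_0$. For small $\eps>0$ there are smooth functions $0\le H_i\le1$, supported in the ball of radius $\eps$ about $u_i$, with $H_i(u_i)=1$ and $\|\Delta H_i\|_{L^1}\le\eps$. For $d\ge3$ one rescales a bump function. For $d=2$ one mollifies the function that equals $1$ on $B_s(u_i)$, vanishes outside $B_{\eps/2}(u_i)$ and is harmonic in between, whose Laplacian has total variation $4\pi/\log(\eps/2s)$.

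The process $\pi_t^N(H_i)-\pi^N_0(H_i)-\int_0^t\langle g(\eta(s)),\Delta_NH_i\rangle\,ds$ is a martingale with variance $O(N^{-d})$. So with probability tending to one, $\pi^N_t(H_i)\ge m_i-2g^*T\eps$ for all $i$ and $t\le T$. Together with conservation of mass this proves the first claim for such $\mu_0$. Finite sums of atoms are dense, and a diagonal argument gives the general case.

Now let $\mu_0$ have a smooth, non-constant density with values in $(0,\rho_c)$. By the first claim and \eqref{eq:pointmass}, every neighbourhood of the constant curve $\mu_0$ has $\PP_N$-probability at least $e^{-CN^d}$ for large $N$, where $C$ depends neither on $T$ nor on the neighbourhood. A lower semicontinuous rate function is therefore at most $C$ at this curve. On the other hand, testing $\Delta\vp=2\nabla\cdot(\vp h)$ with $\log\vp$ shows that the action of the curve is at least $\frac T4\int|\nabla\vp|^2/\vp\,du$. This exceeds $C$ for large $T$.
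\end{proof}

\section{Large deviations in dimension one}

Throughout this section $d=1$. We first collect properties of the free energy and the dissipation. Then we prove the approximation result and the chain rule, and finally we return to the particle system.

\subsection{Free energy and dissipation}
For $r>0$ the supremum in \eqref{eq:F} is attained at $z=\Phi(r)$. The function $F$ is bounded, continuous, convex and non-increasing on $[0,\infty)$. We have
\begin{equation}\label{eq:dualF}
\cF(\mu)=\sup_{z\in C(\T;(0,1])}\Big\{\int\log z\,d\mu+\int\log\frac{Z(1)}{Z(z)}\,du\Big\}\;.
\end{equation}
Indeed, ``$\ge$'' holds since $\log z\le0$. For the converse, consider the Borel function that equals $1$ on a Lebesgue null set carrying $\mu^s$ and $\Phi(\rho)\vee\eps$ elsewhere. Approximate it $(du+\mu)$-a.e.~by continuous functions with values in $[\eps,1]$, and let $\eps\to0$.

In particular $\cF$ is lower semicontinuous. If $\mu\in\cA$ and $\vp_\mu>0$, the supremum in \eqref{eq:dualF} is attained at $z=\vp_\mu$, because $\log\vp_\mu$ vanishes on the condensate. Hence for such $\mu$
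\begin{equation}\label{eq:subdiff}
\cF(\bar\mu)\ge\cF(\mu)+\int\log\vp_\mu\,d(\bar\mu-\mu)\qquad\text{for all }\bar\mu\in\cM_+(\T)\;.
\end{equation}
For $\mu,\bar\mu\in\cA$, the function $w=\vp_\mu-\vp_{\bar\mu}$ is non-negative on the support of $\sigma_\mu$ and non-positive on that of $\sigma_{\bar\mu}$. With Lemma \ref{lem:R} this gives the inequality between measures
\begin{equation}\label{eq:mono}
w\,(\mu-\bar\mu)\ge c_0\,w^2\,du\;.
\end{equation}

\begin{lemma}\label{lem:unique}
Let $h\in L^\infty([0,T]\times\T)$. For given $\mu_0$ there is at most one continuous curve with $\int_0^T\oI(\mu_t)\,dt<\infty$ and
\begin{equation}\label{eq:drift}
\partial_t\mu=\vp''-2(\vp h)'\;.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu,\bar\mu$ be two such curves, $w=\vp-\bar\vp$, and let $U_t$ be the primitive of $\mu_t-\bar\mu_t$ with mean zero. Since fugacities are at most $1$, we have $w\in L^2(0,T;H^1)$. Up to a function of time, $\partial_tU=w'-2hw$. By \eqref{eq:mono},
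\[
\frac d{dt}\,\frac12\|U\|_2^2\le-c_0\|w\|_2^2+2\|h\|_\infty\|w\|_2\|U\|_2\le c_0^{-1}\|h\|_\infty^2\|U\|_2^2\;,
\]
and Gronwall's lemma applies.
\end{proof}

\subsection{Variational characterisation}
We call $(\mu,j)$ a \emph{pair of finite cost} if $\mu$ is a continuous curve, $\partial_t\mu+j'=0$, and the time integral in \eqref{eq:L} is finite. Such a pair is \emph{regular} if, in addition, $\mu_t\in\cA$ for all $t$, the map $t\mapsto\vp_t$ is continuous in $H^1(\T)$, and $j$, $\vp'$ and $1/\vp$ are bounded.

\begin{proposition}\label{prop:approx}
For every pair $(\mu,j)$ of finite cost there are regular pairs $(\mu^n,j^n)$ such that $\mu^n_t\to\mu_t$ uniformly in $t$, $\cF(\mu^n_0)\le\cF(\mu_0)$, and
\begin{equation}\label{eq:strong}
\frac{j^n}{\sqrt{\vp^n}}\to\frac j{\sqrt\vp}\;,\qquad\frac{(\vp^n)'}{\sqrt{\vp^n}}\to\frac{\vp'}{\sqrt\vp}\qquad\text{in }L^2([0,T]\times\T)\;.
\end{equation}
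\end{proposition}

\begin{proof}
\emph{Step 1: Removing the vacuum.}
For $0<\eps<\rho_c$, the curve $\mu_t+\eps\,du$ solves the continuity equation with the same $j$. Its fugacity is $\Theta_\eps(\vp)$, where $\Theta_\eps(z)=\Phi(R(z)+\eps)\ge z$. We have $\Theta'_\eps(z)=R'(z)/R'(\Theta_\eps(z))$ if $R(z)+\eps<\rho_c$, and $\Theta_\eps(z)=1$ otherwise. So $0\le\Theta_\eps'\le Z(1)^2$ by Lemma \ref{lem:R}, and $\Theta_\eps'(z)\to1$ as $\eps\to0$ for every $z<1$.

Hence $\mu_t+\eps\,du\in\cA$ whenever $\mu_t\in\cA$. Since $\vp'=0$ a.e.~on $\{\vp=1\}$, dominated convergence gives \eqref{eq:strong} as $\eps\to0$. The free energy does not increase, as $F$ is non-increasing. By a diagonal argument we may therefore assume that $\mu_t\ge\eps\,du$ for a fixed $\eps\in(0,\rho_c)$. Let $m$ be the mass of $\mu_t$.
\smallskip

\emph{Step 2: Regularisation.}
Extend the pair to negative times by $(\mu_0,0)$. For $\tau\in(0,1)$ put $\delta=\tau^3$ and
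\[
\tilde\mu_t=\frac1\delta\int_{t-\delta}^t\mu_s\,ds\;,\qquad\tilde\jmath_t=\frac1\delta\int_{t-\delta}^tj_s\,ds\;.
\]
This pair solves the continuity equation, and $\|\tilde\jmath\|_{L^2}\le\|j\|_{L^2}$ on $[0,T]\times\T$. The function $\tilde\jmath$ is bounded, because its spatial mean is bounded and $\tilde\jmath_t'=(\mu_{t-\delta}-\mu_t)/\delta$ has total variation at most $2m/\delta$.

Averaging may destroy the trace condition. We restore it with the resolvent $J_\tau$ of Lemma \ref{lem:resolvent}, setting
\[
\mu^\tau_t:=J_\tau\tilde\mu_t=\tilde\mu_t+\tau(\vp_t^\tau)''\;,\qquad V_t:=\int_0^t\tilde\jmath_s\,ds-\tau(\vp_t^\tau)'\;.
\]
By parts (i) and (ii) of that lemma, $\mu_t^\tau\in\cA$, $\vp^\tau\ge\Phi(\eps)$, $(\vp^\tau)'$ is bounded, and $\cF(\mu_0^\tau)\le\cF(\mu_0)$.

For $s<t$, the function $U=-\int_s^t\tilde\jmath_r\,dr$ is a primitive of $\tilde\mu_t-\tilde\mu_s$. Part (iii) then shows that $t\mapsto\vp^\tau_t$ is continuous in $H^1$ and that
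\[
\|V_t-V_s\|_p\le\int_s^t\|\tilde\jmath_r\|_p\,dr\qquad\text{for }p=2,\infty\;.
\]
So $j^\tau:=\partial_tV$ is bounded and $\|j^\tau\|_{L^2}\le\|j\|_{L^2}$. As $\mu_t^\tau=\mu_0-V_t'$, the pair $(\mu^\tau,j^\tau)$ solves the continuity equation and is regular.
\smallskip

\emph{Step 3: Passing to the limit.}
The measure $\tilde\mu_t-\mu_t$ has a primitive of $L^2$ norm at most $\sqrt\delta\|j\|_{L^2}$, and $\|\tau(\vp^\tau_t)'\|_2\le\sqrt{\tau m}$ by Lemma \ref{lem:resolvent}(i). Hence, as $\tau\to0$, we have $\mu_t^\tau\to\mu_t$ uniformly in $t$ and $j^\tau\to j$ in distributions. By the bound on the norms, $j^\tau\to j$ strongly in $L^2$.

By part (iii), $\vp^\tau_t$ differs from the fugacity of $J_\tau\mu_t$ by $O(\sqrt\delta/\tau)=O(\sqrt\tau)$ in $H^1$. Part (iv) and dominated convergence in time now give $\vp^\tau\to\vp$ in $L^2(0,T;H^1)$. All fugacities lie in $[\Phi(\eps),1]$, so \eqref{eq:strong} follows.
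\end{proof}

Formally, $\frac d{dt}\cF(\mu_t)=\int\log\vp_t\,\partial_t\rho_t\,du$. Since $\log\vp_t$ vanishes on the condensate, $\partial_t\rho_t$ may be replaced by $\partial_t\mu_t=-j'$, so that the exchange of mass with the reservoir contributes nothing. This is the mechanism of the chain rule in \cite{EM}, and it can now be made rigorous in our setting.

\begin{proposition}[Chain rule]\label{prop:chain}
For every pair of finite cost,
\begin{equation}\label{eq:chain}
\cF(\mu_T)-\cF(\mu_0)=\int_0^T\!\!\int_\T\frac{j\,\vp'}\vp\,du\,dt\;.
\end{equation}
Consequently, \eqref{eq:MFT} holds.
\end{proposition}

\begin{proof}
For a regular pair and $s<t$, inequality \eqref{eq:subdiff} and the continuity equation give
\[
\int_s^t\!\!\int(\log\vp_s)'\,j_r\,du\,dr\le\cF(\mu_t)-\cF(\mu_s)\le\int_s^t\!\!\int(\log\vp_t)'\,j_r\,du\,dr\;.
\]
The map $t\mapsto\log\vp_t$ is continuous in $H^1$. Summing over finer and finer partitions of $[0,T]$ thus proves \eqref{eq:chain}.

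For a general pair, Proposition \ref{prop:approx} and the lower semicontinuity of $\cF$ give ``$\le$'' in \eqref{eq:chain}. The same inequality for the reversed pair $(\mu_{T-t},-j_{T-t})$ gives ``$\ge$''.

Inserting \eqref{eq:chain} in \eqref{eq:L}, we find $\frac12\cL_T(\mu)=\inf_j\frac14\iint(j+\vp')^2/\vp$. This is \eqref{eq:MFT} under the substitution $j=2\vp h-\vp'$.
\end{proof}

\subsection{Convergence of the relative entropies}
A sequence of path laws $\QQ_N$, possibly defined only along a subsequence, is called \emph{admissible} if the mass is bounded by a constant and $\Ent(\QQ_N|\PP_N)=O(N)$. We now view $\gamma^N=g(\eta_x(t))$ as an element of the ball of radius $g^*$ in $L^\infty([0,T]\times\T)$, with the weak-$*$ topology. For $H\in C^\infty([0,T]\times\T)$ put
\[
\ell_H(\mu,\gamma):=\mu_T(H_T)-\mu_0(H_0)-\int_0^T\mu_t(\partial_tH)\,dt-\int_0^T\!\!\int\gamma H''\,du\,dt\;.
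\]
By Taylor expansion, the exponential martingale of $N\pi_t^N(H_t)$ under $\PP_N$ has terminal value
\begin{equation}\label{eq:mart}
\exp\Big\{N\Big(\ell_H(\pi^N,\gamma^N)-\int_0^T\!\!\int\gamma^N|H'|^2\,du\,dt\Big)+O(1)\Big\}\;,
\end{equation}
where the error is bounded by a constant depending only on $H$, $T$ and $g^*$. We will also use the entropy inequality
\begin{equation}\label{eq:entineq}
\QQ(A)\,\log\frac1{\PP(A)}\le\Ent(\QQ|\PP)+\log2\;.
\end{equation}

\begin{lemma}\label{lem:tight}
Under an admissible sequence, the laws of $(\pi^N,\gamma^N)$ are tight. For every limit point $(\mu,\gamma)$, almost surely, $\mu$ is continuous, $\int_0^T\oI(\mu_t)\,dt<\infty$, and $\gamma_t=\vp_{\mu_t}$ for a.e.~$t$.
\end{lemma}

\begin{proof}
Let $f\in C^\infty(\T)$ and $a>0$. Doob's inequality for the martingales with $H=\pm af$ gives
\[
\PP_N\Big(\sup_{s\le t\le s+\theta}|\pi^N_t(f)-\pi^N_s(f)|>\eps\Big)\le Ce^{-N(a\eps-C\theta)}\;,\qquad C=C(a,f)\;.
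\]
Take a union bound over $s\in\theta\mathbb N_0$, apply \eqref{eq:entineq}, and let $N\to\infty$, $\theta\to0$ and $a\to\infty$ in this order. This controls the uniform modulus of continuity of $\pi^N(f)$ in $\QQ_N$-probability. Since the mass is bounded, tightness and the continuity of $\mu$ follow.

Let $\tau$ be an independent uniform time. Along a further subsequence, $(\pi^N,\gamma^N,\tau,Y^N(\eta(\tau)))$ converges in law to some $(\mu,\gamma,\tau,Y)$, with $\tau$ independent of $(\mu,\gamma)$. The first component of $Y$ is $\mu_\tau$, because $\mu$ is continuous. By Lemma \ref{lem:DV} and Proposition \ref{prop:static}(ii), the second is $\vp_{\mu_\tau}$, and $\E\,\oI(\mu_\tau)<\infty$. For bounded continuous functions $\chi$ and $G$ we have
\[
\E\Big[\chi(\pi^N,\gamma^N)\iint G\gamma^N\Big]=T\,\E\Big[\chi(\pi^N,\gamma^N)\int G_\tau\gamma^N_\tau\,du\Big]\;.
\]
In the limit this becomes $\E[\chi(\mu,\gamma)\iint G_t(\gamma_t-\vp_{\mu_t})\,du\,dt]=0$, which proves the last claim.
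\end{proof}

\begin{proposition}\label{prop:gamma}
\begin{enumerate}
\item[(i)] If $\QQ_N$ is admissible and the law of $\pi^N$ converges to $\QQ$, then $\int\cS\,d\QQ\le\liminf_N\frac1N\Ent(\QQ_N|\PP_N)$.
\item[(ii)] If $\cS(\mu)<\infty$, there are laws $\QQ_N$, with mass at most $\mu_0(\T)+2$, under which $\pi^N\to\mu$ in probability and $\limsup_N\frac1N\Ent(\QQ_N|\PP_N)\le\cS(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The lower bound.}
For $z\in C(\T;(0,1])$ and smooth $H$ let
\[
\Lambda_{z,H}(\mu,\gamma):=\int\log\frac z\alpha\,d\mu_0-\int\log\frac{Z(z)}{Z(\alpha)}\,du+\ell_H(\mu,\gamma)-\iint\gamma|H'|^2\;.
\]
By \eqref{eq:mart} and the product form of the initial law, $\exp(N\Lambda_{z,H}(\pi^N,\gamma^N))$ has expectation $e^{o(N)}$ under $\PP_N$. For finitely many pairs $(z_i,H_i)$, the variational formula for the entropy thus gives
\[
\E_{\QQ_N}\max_i\Lambda_{z_i,H_i}(\pi^N,\gamma^N)\le\frac1N\Ent(\QQ_N|\PP_N)+o(1)\;.
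\]
We pass to the limit using Lemma \ref{lem:tight}. Then we let $(z_i,H_i)$ run through a dense sequence starting with $(\alpha,0)$ and use monotone convergence. It remains to see that $\sup_{z,H}\Lambda_{z,H}(\mu,\vp)\ge\cS(\mu)$ for continuous curves with integrable dissipation.

By \eqref{eq:dualF}, the supremum over $z$ of the first two terms is $\cH(\mu_0)$. Suppose the supremum over $H$ of the other two is finite. The Riesz theorem then provides $h$ in the closure of the functions $H'$ in $L^2(\vp\,du\,dt)$ such that $\ell_H(\mu,\vp)=2\iint\vp hH'$ for all $H$. So \eqref{eq:drift} holds and the supremum equals $\iint\vp h^2$. By \eqref{eq:MFT} this is at least $\frac12\cL_T(\mu)$, which proves (i).
\smallskip

\emph{Step 2: The initial law.}
By Proposition \ref{prop:approx}, \eqref{eq:MFT} and a diagonal argument, it suffices for (ii) to consider a regular pair. We have to achieve mass at most $\mu_0(\T)+1$ and the entropy bound $\cH(\mu_0)+\iint\vp h^2$, where $h=(j+\vp')/(2\vp)$ is bounded.

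The Cram\'er transform of $\nu_\alpha$ is $F(r)+r\log\frac1\alpha+\log\frac{Z(\alpha)}{Z(1)}$ for $r\ge0$. Divide $\T$ into $n$ equal half-open intervals. Let $A_n$ be the event that $\pi_0^N$ and $\mu_0$ differ by less than $n^{-2}$ on each of them. Cram\'er's lower bound holds for arbitrary real i.i.d.~variables \cite[Thm.~2.2.3]{DZ}. Combined with Jensen's inequality and the monotonicity of $F$, it gives $\liminf_N\frac1N\log\nu(A_n)\ge-\cH(\mu_0)$. We take $\nu(\,\cdot\,|A_{n})$ as initial law, with $n=n(N)\to\infty$ slowly. Its relative entropy is at most $N\cH(\mu_0)+o(N)$, and $\pi^N_0\to\mu_0$.
\smallskip

\emph{Step 3: The dynamics.}
Let $h_x(t)$ be the average of $h_t$ over $[\frac xN,\frac{x+1}N)$. Under $\QQ_N$, let a particle jump from $x$ to $x+1$ at rate $N^2g(\eta_x)e^{h_x/N}$, and from $x+1$ to $x$ at rate $N^2g(\eta_{x+1})e^{-h_x/N}$. Since $se^s-e^s+1=s^2/2+O(s^3)$, the change of rates contributes
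\begin{equation}\label{eq:cost}
\E_{\QQ_N}\int_0^T\sum_x\frac{g(\eta_x)+g(\eta_{x+1})}2\,h_x^2\,dt+O(1)
\end{equation}
to the relative entropy. In particular the sequence is admissible.

The step functions $h_x$ and $h_{x-1}$ are bounded and converge to $h$ in $L^2$. By Dynkin's formula, $\ell_H(\pi^N,\gamma^N)-2\iint\gamma^NhH'$ is therefore, up to $o(1)$, a centred variable with variance $O(1/N)$. By Lemma \ref{lem:tight}, every limit point has integrable dissipation and solves \eqref{eq:drift} with initial datum $\mu_0$. Lemma \ref{lem:unique} shows that $(\pi^N,\gamma^N)\to(\mu,\vp)$ in probability. Hence \eqref{eq:cost} equals $N\iint\vp h^2+o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LDP}]
Formula \eqref{eq:MFT} was shown in Proposition \ref{prop:chain}. The lower bound for open sets follows from Proposition \ref{prop:gamma}(ii) and \eqref{eq:entineq}.

Let $A$ be closed, and let $A_m$ be the set of curves in $A$ with mass at most $m$. The law $\QQ_N=\PP_N(\,\cdot\,|\pi^N\in A_m)$ has relative entropy $-\log\PP_N(\pi^N\in A_m)$. Along any subsequence on which this is $O(N)$, Lemma \ref{lem:tight} provides a limit point, which is concentrated on $A$. Proposition \ref{prop:gamma}(i) then gives
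\[
\limsup_N\frac1N\log\PP_N(\pi^N\in A_m)\le-\inf_A\cS\;.
\]
By the exponential Chebyshev inequality, the mass exceeds $m$ with probability at most $(\alpha^mZ(1)/Z(\alpha))^N$. Letting $m\to\infty$ yields the upper bound.

Finally, suppose that $\cS(\mu^n)\le c$ for all $n$. The masses are bounded, as $\cF\ge0$ and $\cL_T\ge0$. By Proposition \ref{prop:gamma}(ii) there are $N_n\uparrow\infty$ and laws $\QQ_{N_n}$ with bounded mass and relative entropy at most $(c+1/n)N_n$, under which the law of $\pi^{N_n}$ is within Prokhorov distance $1/n$ of $\delta_{\mu^n}$. By Lemma \ref{lem:tight}, a subsequence of $\mu^n$ converges to some $\mu$, and $\cS(\mu)\le c$ by Proposition \ref{prop:gamma}(i). So the sublevel sets of $\cS$ are compact.
\end{proof}

\appendix

\section{A resolvent estimate}

Here we collect the properties of the resolvent of \eqref{eq:PDE} on the circle that were used in Proposition \ref{prop:approx}. The $L^2$ estimates are the usual ones for monotone operators in $H^{-1}$, see \cite{Br}.

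\begin{lemma}\label{lem:resolvent}
Let $\tau>0$ and $0<\eps<\rho_c$. To every $\mu\in\cM_+(\T)$ with $\mu\ge\eps\,du$ one can associate $J_\tau\mu\in\cA$, with fugacity $\hat\vp$, such that $J_\tau\mu=\mu+\tau\hat\vp''$ and the following holds, where $m=\mu(\T)$.
\begin{enumerate}
\item[(i)] $\hat\vp\ge\Phi(\eps)$, $\ \tau\|\hat\vp'\|_\infty\le2m$, and $\tau\|\hat\vp'\|_2^2\le m$.
\item[(ii)] $\cF(J_\tau\mu)\le\cF(\mu)$.
\item[(iii)] If $\mu_1-\mu_2=U'$, $w=\hat\vp_1-\hat\vp_2$ and $\hat U=U+\tau w'$, then
\[
\|\hat U\|_2^2+2\tau c_0\|w\|_2^2+\tau^2\|w'\|_2^2\le\|U\|_2^2\;,\qquad\|\hat U\|_\infty\le\|U\|_\infty\;.
\]
\item[(iv)] If $\mu\in\cA$, then $\|\hat\vp'\|_2\le\|\vp_\mu'\|_2$, and $\hat\vp\to\vp_\mu$ in $H^1(\T)$ as $\tau\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $R$ by $R(z)=z$ for $z<0$. Let $\hat\vp$ minimise the strictly convex and coercive functional
\[
\frac\tau2\int|v'|^2\,du+\int\!\!\int_0^{v(u)}R(z)\,dz\,du-\int v\,d\mu
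\]
over all $v\in H^1(\T)$ with $v\le1$. The Euler--Lagrange conditions say that $\sigma:=\mu+\tau\hat\vp''-R(\hat\vp)\,du$ is a non-negative measure supported in $\{\hat\vp=1\}$. Testing with $v=(\Phi(\eps)-\hat\vp)_+$ gives $0\ge\int(\eps-R(\hat\vp))v\,du+\tau\|v'\|_2^2$, so $v=0$. Thus $J_\tau\mu:=R(\hat\vp)\,du+\sigma$ belongs to $\cA$ and has fugacity $\hat\vp\ge\Phi(\eps)$.

The measure $\tau\hat\vp''=J_\tau\mu-\mu$ has total variation at most $2m$, and $\tau\|\hat\vp'\|_2^2=\int\hat\vp\,d(\mu-J_\tau\mu)\le m$. This proves (i). Part (ii) follows from \eqref{eq:subdiff}, since $\int\log\hat\vp\,d(\mu-J_\tau\mu)=\tau\int|\hat\vp'|^2/\hat\vp\,du\ge0$.

In (iii), the function $\hat U$ has bounded variation and $\hat U'=J_\tau\mu_1-J_\tau\mu_2$. The first inequality follows by expanding $\|\hat U-\tau w'\|_2^2$ and using \eqref{eq:mono}. For $k\in\mathbb N$, the chain rule for functions of bounded variation gives $(\hat U^{2k-1})'=a\,\hat U'$ with a bounded Borel function $a\ge0$. By \eqref{eq:mono} again,
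\[
\int\hat U^{2k-1}(\hat U-U)\,du=-\tau\int a\,w\,d(J_\tau\mu_1-J_\tau\mu_2)\le0\;.
\]
Hence $\|\hat U\|_{2k}\le\|U\|_{2k}$, and we let $k\to\infty$.

For (iv), we test the equation with $\hat\vp-\vp_\mu$ and obtain from \eqref{eq:mono}
\[
c_0\|\hat\vp-\vp_\mu\|_2^2+\tau\int\hat\vp'(\hat\vp'-\vp_\mu')\,du\le0\;.
\]
This gives $\|\hat\vp'\|_2\le\|\vp_\mu'\|_2$ and $\hat\vp\to\vp_\mu$ in $L^2$. The derivatives then converge weakly, and by the bound on their norms also strongly.
\end{proof}

\section{Existence and uniqueness of weak solutions}

We use the following classical facts on the filtration equation with a non-decreasing Lipschitz non-linearity, see \cite{Br,Va}. For $0\le\rho_0\in L^\infty(\T^d)$, equation \eqref{eq:PDE} has a bounded non-negative distributional solution $\rho\in C([0,\infty);L^1)$. It depends monotonically on $\rho_0$ and satisfies
\[
\int_0^\infty\|\nabla\Phi(\rho_t)\|_2^2\,dt\le\int\!\!\int_0^{\rho_0(u)}\Phi(r)\,dr\,du\;.
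\]
Here the right-hand side is at most $\int\rho_0\,du$, because $\Phi\le1$.

\begin{lemma}\label{lem:exist}
For every $\mu_0\in\cM_0(\T^d)$ there is a unique weak solution of \eqref{eq:PDE} starting from $\mu_0$. If $\mu_0$ is absolutely continuous, so is every $\mu_t$.
\end{lemma}

\begin{proof}
\emph{Step 1: Uniqueness.}
Let $\mu^1,\mu^2$ be weak solutions with the same initial datum. Put $a_i=P_\delta\vp_{\mu^i_t}$ and $\varrho_i=P_\delta\mu_t^i$. Then
\[
(a_1-a_2)(\varrho_1-\varrho_2)\ge(a_2-a_1)\big(R(a_1)-\varrho_1\big)+(a_1-a_2)\big(R(a_2)-\varrho_2\big)\ge-\omega_\delta[\mu_t^1]-\omega_\delta[\mu_t^2]\;,
\]
by the monotonicity of $R$ and \eqref{eq:defect}. Since $\partial_t\varrho_i=\Delta a_i$, we obtain in the homogeneous $H^{-1}$ norm
\[
\frac12\|P_\delta(\mu^1_T-\mu^2_T)\|_{H^{-1}}^2\le\int_0^T\!\!\int\big(\omega_\delta[\mu^1_t]+\omega_\delta[\mu^2_t]\big)\,du\,dt\;.
\]
The right-hand side tends to zero with $\delta$ by Lemma \ref{lem:defect}, so $\mu_T^1=\mu_T^2$.
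\smallskip

\emph{Step 2: Data in $H^{-1}$.}
Let $\rho^n$ be the solution with the bounded datum $P_{1/n}\mu_0$, and $\vp^n=\Phi(\rho^n)$. By Lemma \ref{lem:R},
\[
\frac d{dt}\,\frac12\|\rho^n-\rho^l\|_{H^{-1}}^2+c_0\|\vp^n-\vp^l\|_2^2\le0\;.
\]
So $\rho^n$ converges in $C([0,T];H^{-1})$ to a continuous curve $\mu$ of non-negative measures. Also $\vp^n$ converges to some $\vp$, strongly in $L^2$ and weakly in $L^2(0,T;H^1)$. Clearly $\partial_t\mu=\Delta\vp$.

The functions $\sigma^n=\rho^n-R(\vp^n)\ge0$ converge strongly in $L^2(0,T;H^{-1})$ to $\sigma=\mu-R(\vp)\,du$, and $(1-\vp^n)\sigma^n=0$. Hence the duality pairing of $\sigma_t$ with $1-\vp_t$ has integral zero in time. For a.e.~$t$ this pairing equals $\lim_{\delta\to0}\int(1-P_\delta\vp_t)\,d\sigma_t\ge0$, so it vanishes. By Remark \ref{rem:ident}, $\mu$ is a weak solution. By construction it depends monotonically on $\mu_0$.
\smallskip

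\emph{Step 3: General data.}
Let $\mu_0^n\uparrow\mu_0$ with $0\le\mu_0^n\in H^{-1}$. The corresponding solutions increase to a curve $\mu$. By conservation of mass, the convergence holds in total variation, uniformly in time. Hence $\vp_{\mu_t^n}\uparrow\vp_{\mu_t}$, the condensates converge in total variation, and the equation passes to the limit. So does the reservoir condition, because
\[
\int(1-P_\delta\vp_{\mu_t})\,d\sigma_{\mu_t}\le\int(1-P_\delta\vp_{\mu^n_t})\,d\sigma_{\mu^n_t}+\|\sigma_{\mu_t}-\sigma_{\mu^n_t}\|_{TV}\;.
\]
If $\mu_0=\rho_0\,du$, we take $\mu_0^n=(\rho_0\wedge n)\,du$. By uniqueness the $\mu_t^n$ have bounded densities, so $\mu_t$ is absolutely continuous.
\end{proof}

\end{document}
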